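# An isomorphic Banach–Stone–Kadison theorem for II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ and $N$ be II₁ factors. We prove that if the predual of $M$ embeds as a Banach space into the predual of $N$, then $M$ or $M^{\rm op}$ embeds into an amplification of $N$. The same conclusion holds if there is any nonzero continuous linear map $L_p(M)\to L_p(N)$ with $0\le p<1$. In particular, the hyperfinite factor and the free group factor have non-isomorphic preduals. We classify the preduals of II$_\infty$ factors and of McDuff factors up to Banach space isomorphism. We also show that Connes embeddability is an isomorphic invariant.

## 1. Introduction

### Previous results

Kadison [Ka] proved that surjective linear isometries of C\*-algebras come from Jordan isomorphisms. Yeadon [Ye] proved the analogue for noncommutative $L_p$-spaces. Huang, Kudaybergenov and Yan [HKY] recently proved it for the algebras $LS(M)$ of locally measurable operators. These theorems use the exact value of a norm or $F$-norm. We ask how much of the algebra is determined by the linear topology alone.

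The best known answers concern the type of the algebra, or hyperfinite algebras.

- Haagerup, Rosenthal and Sukochev [HRS] separated the $L_p$-spaces of finite and infinite algebras for $1\le p<2$. They also classified the hyperfinite semifinite case, and showed that all free group factors have isomorphic preduals.
- Huang and Sukochev [HS] separated type III from semifinite algebras for $0\le p\ne2<\infty$. For hyperfinite algebras of type III, see [HM, GHZ].
- Pisier [Pi] proved that the free group factor $L\mathbb F_2$ is isomorphic as a Banach space to $B(\ell_2)$, and hence to the hyperfinite II₁ factor $R$.

We know of no earlier result that separates $L_p(L\mathbb F_2)$ from $L_p(R)$ as topological vector spaces, for any $p$.

### New results

A *tracial algebra* is a von Neumann algebra $N$ with a faithful normal tracial state $\tau$. We write $L_0(N)$ for the algebra of affiliated operators with the measure topology. For a II₁ factor this is $LS(N)$, with the topology of the $F$-norms in [HKY].

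For a II₁ factor $M$ and a tracial algebra $N$, write $M\prec N$ if there is a nonzero \*-homomorphism or \*-anti-homomorphism $M\to M_n(N)$ for some $n$. Such a map is injective and scales the trace by a constant. If $N$ is a II₁ factor, then $M\prec N$ means that $M$ or $M^{\rm op}$ is isomorphic to a subfactor of some amplification $N^t$. If $e\neq0$ is a projection, then $eMe\prec N$ implies $M\prec N$.

**Theorem A.** *For II₁ factors $M$ and $N$, the following are equivalent.*

*(a) $M\prec N$.*

*(b) $L_1(M)$ is isomorphic, as a Banach space, to a subspace of $L_1(N\bar\otimes B(\ell_2))$.*

*(c) $L_1(M)$ is isometric to a 1-complemented subspace of $L_1(M_n(N))$ for some $n$.*

*(d) For some, equivalently every, $p\in[0,1)$, there is a nonzero continuous linear map $L_p(M)\to L_p(N)$.*

No positivity or complete boundedness is assumed. Theorem A therefore turns non-embedding theorems for factors into theorems about their $L_p$-spaces.

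**Corollary.** *Let $0\le p\le1$.*

1. *If $M$ is a II₁ factor and $L_p(M)$ embeds isomorphically into $L_p(R)$, then $M\cong R$. Every continuous linear map $LS(L\mathbb F_2)\to LS(R)$ is zero.*
2. *The $L_p$-spaces of $R$, $L\mathbb F_2$, $L\mathbb F_2\bar\otimes R$ and $L(SL_3(\mathbb Z))$ are pairwise non-isomorphic.*
3. *There are continuum many II₁ factors with separable predual whose $L_p$-spaces are pairwise non-embeddable.*

**Theorem B.** *Let $M$ and $N$ be II₁ factors. The preduals of $M\bar\otimes B(\ell_2)$ and $N\bar\otimes B(\ell_2)$ are isomorphic Banach spaces if and only if $M\prec N$ and $N\prec M$. If $M$ and $N$ have nontrivial fundamental groups, for instance if they are McDuff, the same condition is equivalent to $M_*\cong N_*$.*

Kirchberg [Ki] characterized Connes embeddability by almost isometric finite representability of the predual in the trace class $S_1$. We allow an arbitrary constant.

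**Theorem C.** *Let $M$ be a II₁ factor with separable predual. Suppose that, for some $\lambda<\infty$, every finite-dimensional subspace of $M_*$ is $\lambda$-isomorphic to a subspace of $S_1$. Then $M$ embeds into $R^\omega$.*

*Consequently, by [JNVWY], some II₁ factor with separable predual is not isomorphic as a Banach space to any quotient of any $B(H)$.*

All three theorems rest on the next one. A *symmetry* is a self-adjoint unitary.

**Theorem D.** *Let $M$ be a II₁ factor, $N$ a tracial algebra, and $T:L_1(M)\to L_1(N)$ a bounded operator. If $\inf\{\|Ts\|_1:s\in M\text{ a symmetry}\}>0$, then $M\prec N$.*

We do not treat $1<p<\infty$.

### Method

Section 3 shows that $T$ is almost a weighted homomorphism or anti-homomorphism on a suitable corner. The commutative models for this step are due to Dor [Do], Enflo and Starbird [ES], Kalton [Kal] and Kwapień [Kw].

Section 4 produces an exact homomorphism. For $M=R$ one could use amenability; compare [AT]. In general the unitary group has no invariant mean. We instead insert the variable at a random position in a long random word. The use of long words to obtain orthogonality was suggested by [PV2]. The last step is Popa's intertwining argument [Po].

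Section 5 treats semifinite targets. Section 6 treats $p<1$, by proving a noncommutative Nikishin–Maurey theorem.

## 2. Tools

We write $\|x\|$ for the operator norm, and $\operatorname{rk}x$ for the trace of the support of $|x|$. Put
$$\rho(x)=\tau\big(|x|(1+|x|)^{-1}\big).$$
The function $\rho$ is subadditive and is at most $\|x\|_1$. On a tracial algebra it defines the measure topology. Both $\operatorname{rk}$ and $\|\cdot\|_1$ are lower semicontinuous in measure, and $L_0$ is complete for the metric $\operatorname{rk}(x-y)$. See [FK] for background.

We use four published results.

**(T1) Grothendieck's inequality** [Ha, Theorem 1.1 and Proposition 2.3]. Let $Q,P$ be tracial. Let $S:L_1(Q)\to L_1(P)$ be bounded, with $\|Sx\|_1\le\|x\|$ for $x\in Q$. The bilinear form $\tau(S(x)y)$ is separately normal. Hence there is $d\in L_1(P)_+$ with $\tau(d)=1$ and
$$|\tau(S(x)y)|\le2\|x\|\,\tau\big(d(y^*y+yy^*)\big)^{1/2}\qquad(x\in Q,\ y\in P).$$
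By duality this has two consequences.

- (i) For projections $r\in P$, we have $\sup_{\|x\|\le1}\|S(x)r\|_1\to0$ as $\tau(r)\to0$.
- (ii) The projection $q=1_{[0,K]}(d)$ satisfies $\tau(1-q)\le1/K$ and $\|qS(x)q\|_2\le2\sqrt{2K}\,\|x\|$.

**(T2) Goldstein's theorem** [Go; HL]. Let $B$ be a bounded bilinear form on a C\*-algebra $A$. Suppose that $B(a,b)=0$ whenever $a,b$ are self-adjoint and $ab=0$. Then $B(x,y)=\alpha(xy)+\beta(yx)$ for some $\alpha,\beta\in A^*$.

**(T3) Størmer's theorem** [St, Theorem 3.3]. Let $\Phi$ be a Jordan \*-homomorphism from a C\*-algebra into a von Neumann algebra $\mathcal P$. There is a projection $z\in\mathcal P$, commuting with the range, such that $z\Phi$ is multiplicative and $(1-z)\Phi$ is anti-multiplicative.

**(T4) Voiculescu's inequality** (see [Ju, Section 7]). Let $a_1,\dots,a_m$ be contractions in a tracial algebra. If they are free over a subalgebra $N$ and $E_N(a_j)=0$, then $\|\sum a_j\|\le1+2\sqrt m$.

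### Limits of tracial algebras

Let $(P_i)_{i\in I}$ be tracial algebras. Let $m$ be a mean on $I$, that is, a state on $\ell_\infty(I)$. The trace $(y_i)\mapsto m(\tau(y_i))$ on $\prod P_i$ generates a tracial algebra $\mathcal P=\prod_mP_i$ in its GNS representation. Write $[y_i]$ for the image of $(y_i)$. If $m$ is an ultrafilter, $\mathcal P$ is the usual tracial ultraproduct, in which projections and unitaries lift.

Call a family $y_i\in L_0(P_i)$ *tight* if $\sup_i\tau(1_{(K,\infty)}(|y_i|))\to0$ as $K\to\infty$. Families bounded in $L_1$ are tight. Tight families form a \*-algebra, in which bounded families are dense for the metric $\sup_i\operatorname{rk}(y_i-y_i')$.

For bounded families, $\operatorname{rk}[y_i]\le\sup_i\operatorname{rk}y_i$. So $[\,\cdot\,]$ extends to a unital \*-homomorphism from tight families to $L_0(\mathcal P)$. It commutes with $y\mapsto(1+y^*y)^{-1}$. Therefore $g(|[y_i]|)=[g(|y_i|)]$ for every $g\in C[0,\infty]$, and
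$$\|[y_i]\|_r^r=\sup_K\,m\big(\tau(\min(|y_i|^r,K))\big)\qquad(r=1,2).\tag{1}$$

### Near equality in the triangle inequality

**Lemma 2.1.** *Let $N$ be semifinite and $h\in L_1(N)_+$. Let $w$ be a partial isometry with $w^*wh=h$. Suppose that $0<\varepsilon\le1$ and*
$$\|a\|_1+\|wh-a\|_1\le(1+\varepsilon)\|h\|_1 .$$
*Then there is $a'$ with $0\le a'\le h$ and $\|a-wa'\|_1\le7\varepsilon^{1/4}\|h\|_1$.*

*Proof.* Assume $\|h\|_1=1$ and put $b=wh-a$. Since $\tau(w^*a)+\tau(w^*b)=1$, we have $\|a\|_1-\operatorname{Re}\tau(w^*a)\le\varepsilon$.

Write $a=v|a|$. Expanding the squares shows that $\|(v-w)|a|^{1/2}\|_2^2$ and $\|(w^*v-1)|a|^{1/2}\|_2^2$ are at most $2\varepsilon$. Hence
$$\|a-w|a|\|_1\le2\sqrt\varepsilon,\qquad\|w^*a-|a|\|_1\le2\sqrt\varepsilon .$$
The same holds for $b$, so $h'=|a|+|b|$ satisfies $\|h-h'\|_1\le4\sqrt\varepsilon$. The Powers–Størmer inequality gives $\|h^{1/2}-h'^{1/2}\|_2\le2\varepsilon^{1/4}$.

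Write $|a|=h'^{1/2}xh'^{1/2}$ with $0\le x\le1$, and put $a'=h^{1/2}xh^{1/2}$. Then $\||a|-a'\|_1\le5\varepsilon^{1/4}$, and the lemma follows. ∎

## 3. Finding an almost homomorphism

In this section $T$ is as in Theorem D. We assume $\|T\|\le1$ and $\|Ts\|_1\ge c>0$ for all symmetries $s$. In the statements, corners carry their normalized traces.

**Proposition 3.1.** *There are nonzero corners $Q_n$ of $M$ and $P_n$ of $N$, and bounded maps $\phi_n:L_1(Q_n)\to L_1(P_n)$, such that $\phi_n(1)=1$ and*
$$\sup_{f\in\operatorname{Proj}Q_n}\operatorname{dist}_{L_1}\big(\phi_n(f),\operatorname{Proj}P_n\big)\longrightarrow0 .$$

*Proof.* A *partition* means a finite family $(e_k)$ of projections of $M$ with sum $1$.

**Step 1: a lower bound for all partitions.** For $\delta>0$, put $r_k=1_{[\delta,\infty)}(|Te_k|)$ and $t_k=\tau(r_k)$. We claim that for some $\delta>0$, every partition satisfies
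$$\sum_kt_k\ge\delta.\tag{2}$$

The elements $a_k=(Te_k)(1-r_k)$ satisfy $\sum\|a_k\|_2^2\le\delta\sum\|Te_k\|_1\le\delta$. Choose signs $\epsilon_k$ with $\|\sum\epsilon_ka_k\|_2\le\sqrt\delta$. Put $s=\sum\epsilon_ke_k$ and $r=\bigvee r_k$. Then $(Ts)(1-r)=(\sum\epsilon_ka_k)(1-r)$, so
$$c\le\sqrt\delta+\|(Ts)r\|_1 .$$
If (2) fails, then $\tau(r)<\delta$. For small $\delta$ this contradicts (T1)(i). Fix such a $\delta$.

**Step 2: choice of a corner of $M$.** Put $\nu=\|\cdot\|_1+\rho$. Every partition has $\sum\nu(Te_k)\le2$. Given $n$, choose a partition for which this sum is within $1/n$ of its supremum. Put
$$d_k=\sup_{f\le e_k}\big(\nu(Tf)+\nu(T(e_k-f))-\nu(Te_k)\big),$$
where $f$ ranges over projections. Splitting all the $e_k$ at once shows that $\sum d_k\le1/n$. Thus $\sum_k(nd_k+\|Te_k\|_1)\le2$. By (2), some $k$ satisfies
$$t_k>0,\qquad nd_k+\|Te_k\|_1\le(2/\delta)\,t_k .$$

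Call this projection $e(n)$, and put $Q_n=e(n)Me(n)$. Write $Te(n)=w_nh_n$ with $w_n$ unitary and $h_n\ge0$. Put $T_n=w_n^*T$.

For the rest of the proof, all norms and $\rho$ on $N$ refer to the trace $\tau_n=\tau/t_k$. Then
$$\tau_n(1_{[\delta,\infty)}(h_n))=1,\qquad\delta\le\|h_n\|_1\le2/\delta .$$
Both $\|\cdot\|_1$ and $\rho$ are subadditive. So for every projection $f\in Q_n$,
$$\begin{aligned}\|T_nf\|_1+\|h_n-T_nf\|_1-\|h_n\|_1&\le2/(n\delta),\\ \rho(T_nf)+\rho(h_n-T_nf)-\rho(h_n)&\le2/(n\delta).\end{aligned}\tag{3}$$

**Step 3: choice of a corner of $N$.** Put $\kappa_n=h_n(1+h_n)^{-1}$. The measures $\mu_n(B)=\tau_n(\kappa_n^21_B(\kappa_n))$ on $[0,1]$ have mass at most $2/\delta$. Passing to a subsequence, we may assume that they converge weakly to a measure $\mu$.

Choose $0<t_0<\delta/(1+\delta)$ with $\mu\{t_0\}=0$, and put $\chi(t)=t^{-1}1_{[t_0,1]}(t)$. Define
$$p_n=1_{[t_0,1]}(\kappa_n),\qquad\gamma_n=\chi(\kappa_n),\qquad\sigma_n=\gamma_n^{1/2}(1+h_n)^{-1/2}.$$
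Then $1\le\tau_n(p_n)\le2/(\delta t_0)$. The quantities $\|\sigma_n\|$, $\|\gamma_n\|$ and $\|\gamma_n\|_2$ are bounded in $n$.

Put $P_n=p_nNp_n$ and $\phi_n(x)=\sigma_nT_n(x)\sigma_n$. Then $\phi_n(e(n))=\gamma_n\kappa_n=p_n$.

**Step 4: projections go almost to projections.** Let $f_n\in Q_n$ be arbitrary projections. We drop the index $n$ where no confusion can arise.

By (3) and Lemma 2.1, there are $a,b\ge0$ with $a+b=h$ and $\|T_nf_n-a\|_1\to0$. Since $\rho$ is 1-Lipschitz on $L_1$, (3) gives $\rho(a)+\rho(b)-\rho(h)\to0$.

Put $G=(1+h)^{-1}$. We have $\rho(h)=\tau_n(aG)+\tau_n(bG)$ and $\rho(b)\ge\tau_n(bG)$. We also have
$$(1+a)^{-1}-G=GbG+Gb(1+a)^{-1}bG\ \ge\ GbG .$$
It follows that $\tau_n(aGbG)\to0$.

Thus the positive contractions $\alpha=G^{1/2}aG^{1/2}$ and $\beta=G^{1/2}bG^{1/2}$ satisfy
$$\alpha+\beta=\kappa,\qquad\|\alpha\beta\|_2^2\le\tau_n(\alpha\beta)\to0 .$$
In particular $\|[\alpha,\kappa]\|_2\to0$. The same then holds with any fixed polynomial in $\kappa$ in place of $\kappa$.

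Given $\eta>0$, choose a polynomial $\pi$ with $\int|\chi(t)/t-\pi(t)|^2\,d\mu<\eta^2$. The integrand is bounded and continuous $\mu$-almost everywhere, so $\limsup\|\gamma-\kappa\pi(\kappa)\|_2\le\eta$. Hence $\|[\alpha,\gamma]\|_2\to0$.

Put $y=\sigma a\sigma=\gamma^{1/2}\alpha\gamma^{1/2}$. Then $p-y=\gamma^{1/2}\beta\gamma^{1/2}$, so $0\le y\le p$. Moreover,
$$\tau_n(y(p-y))=\tau_n(\alpha\gamma\beta\gamma)=\tau_n([\alpha,\gamma]\beta\gamma)+\tau_n(\gamma\alpha\beta\gamma)\to0 .$$
Therefore $\|y-1_{[1/2,1]}(y)\|_1\le2\tau_n(y(p-y))\to0$. Also $\|\phi_n(f_n)-y\|_1\to0$.

Since $\tau_n(p_n)\ge1$, these limits remain zero for the normalized trace of $P_n$. The $f_n$ were arbitrary, so the convergence is uniform. ∎

**Proposition 3.2.** *Let $\varepsilon>0$. After replacing $N$ by $N^{\rm op}$ if necessary, there are nonzero corners $Q$ of $M$ and $P$ of $N$, a bounded linear map $\phi:L_1(Q)\to L_1(P)$, and a map $v:U(Q)\to U(P)$ between the unitary groups, such that*
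$$\|\phi(u)-v(u)\|_1\le\varepsilon,\qquad\|v(uu')-v(u)v(u')\|_1\le\varepsilon\qquad(u,u'\in U(Q)).\tag{4}$$

*Proof.* Let $\mathcal U$ be a free ultrafilter on $\mathbb N$, and put $\mathcal P=\prod_{\mathcal U}P_n$. Every positive contraction in $Q_n$ has the form $\sum_{j\ge1}2^{-j}f_j$ with projections $f_j$. So its image under $\phi_n$ is uniformly within $o(1)$ in $L_1$ of a positive contraction.

Hence $\Phi((x_n))=[\phi_n(x_n)]$ defines a unital positive map $\prod Q_n\to\mathcal P$. If $(y_n)$ is a bounded representative of $\Phi((x_n))$, then $\lim_{\mathcal U}\|\phi_n(x_n)-y_n\|_1=0$.

The map $\Phi$ sends projections to projections, and therefore preserves their orthogonality. By the spectral theorem it is a Jordan \*-homomorphism. Take $z$ as in (T3). After passing to $N^{\rm op}$ if necessary, we may assume $z\ne0$.

Lift $z$ to projections $z_n\in P_n$, and put $\psi_n=z_n\phi_n(\cdot)z_n$. For $u\in U(Q_n)$, choose $v_n(u)\in U(z_nP_nz_n)$ whose $L_1$-distance from $\psi_n(u)$ is within $1/n$ of the infimum.

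For any sequence of unitaries $u_n$, the element $z\Phi((u_n))$ is a unitary of $z\mathcal Pz$, so it lifts to unitaries. Hence
$$\lim_{\mathcal U}\|\psi_n(u_n)-v_n(u_n)\|_1=0,\qquad[v_n(u_n)]=z\Phi((u_n)).$$
Since $z\Phi$ is multiplicative, $\lim_{\mathcal U}\|v_n(u_nu_n')-v_n(u_n)v_n(u_n')\|_1=0$ as well.

The sequences were arbitrary, and $\lim_{\mathcal U}\tau(z_n)>0$. So (4) holds for $Q_n$, $z_nP_nz_n$, $\psi_n$ and $v_n$, for some $n$. ∎

## 4. Finding an exact homomorphism

Theorem D follows from Proposition 3.2 and the next result.

**Proposition 4.1.** *Let $Q$ be a II₁ factor and $P$ a tracial algebra. Suppose that a bounded linear map $\phi:L_1(Q)\to L_1(P)$ and a map $v:U(Q)\to U(P)$ satisfy (4) with $\varepsilon=1/100$. Then there is a nonzero \*-homomorphism $Q\to M_n(P)$ for some $n$.*

*Proof.* By (T1)(ii), there is a projection $q\in P$ with $\tau(1-q)\le\varepsilon$ such that $\theta=q\phi(\cdot)q$ satisfies $\|\theta(x)\|_2\le C\|x\|$ for some $C$. Then $\|\theta(u)-v(u)\|_1\le3\varepsilon$ for all unitaries $u$.

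**Step 1: random words.** We construct a tracial algebra $\mathcal P\supset P$ and a bounded linear map $\Psi:Q\to L_2(\mathcal P)$ with two properties:
$$\|\Psi(u)-v(u)\|_1\le5\varepsilon\quad\text{for all }u\in U(Q);\tag{5}$$
$$\text{for each }y\in P,\quad\tau(y\,\Psi(u)^*\Psi(u))\text{ does not depend on }u\in U(Q).\tag{6}$$

Let $F\subset U(Q)$ be finite and nonempty, and put $L=|F|^2$. Give $\Omega_F=F^L\times\{1,\dots,L\}$ the uniform probability. At the point $(u_1,\dots,u_L,j)$, put
$$X_j=u_1\cdots u_{j-1},\qquad Y_j=u_{j+1}\cdots u_L,\qquad\Psi_F(x)=v(X_j)^*\,\theta(X_jxY_j)\,v(Y_j)^* .$$
This defines a linear map $\Psi_F:Q\to L_2(\ell_\infty(\Omega_F)\otimes P)$ of norm at most $C$. By (4), it satisfies (5).

Fix $K>0$, $y\in P$ and $u,u'\in F$. Put
$$g(t)=\min(t^2,K),\qquad S=g(|\theta(u_1\cdots u_L)|),\qquad\xi_j=|F|\big(1_{\{u_j=u\}}-1_{\{u_j=u'\}}\big).$$
We have $g(|\Psi_F(u)|)=v(Y_j)\,g(|\theta(X_juY_j)|)\,v(Y_j)^*$, and $(X_j,Y_j)$ is independent of $u_j$. Therefore
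$$\tau\big(y\,g(|\Psi_F(u)|)\big)-\tau\big(y\,g(|\Psi_F(u')|)\big)=\mathbb E\,\tau(DS),$$
where
$$D=\frac1L\sum_{j=1}^L\xi_j\,v(Y_j)^*y\,v(Y_j).$$

The summands of $D$ are orthogonal in $L_2(F^L;L_2(P))$. Indeed, if $i<j$, then $\xi_i$ has mean zero and is independent of $(Y_i,\xi_j,Y_j)$. Since $\mathbb E\xi_j^2\le2|F|$ and $\|S\|\le K$, we get
$$|\mathbb E\,\tau(DS)|\le K\sqrt{2|F|/L}\;\|y\|_2=K\sqrt{2/|F|}\;\|y\|_2 .$$

Take an ultrafilter on the sets $F$ that contains $\{F:F\supset F_0\}$ for every finite $F_0$. Let $\mathcal P$ be the ultraproduct of the algebras $\ell_\infty(\Omega_F)\otimes P$, and put $\Psi(x)=[\Psi_F(x)]$.

By (1), $\Psi$ is bounded into $L_2(\mathcal P)$ and satisfies (5). The last estimate shows that $\tau(y\,g(|\Psi(u)|))$ does not depend on $u$. Letting $K\to\infty$ gives (6).

**Step 2: a bimodule.** For $y\in P$, consider the bounded bilinear form
$$B_y(x,x')=\tau\big(y\,\Psi(x^*)^*\Psi(x')\big)$$
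on $Q$. Let $e,f$ be orthogonal projections, and put $u=e+\zeta f+\zeta'(1-e-f)$ with $\zeta,\zeta'\in\mathbb T$. By (6), $B_y(u^*,u)$ is constant. Its coefficient of $\zeta$ is $B_y(e,f)$, which must therefore vanish.

By spectral approximation, $B_y(a,b)=0$ for all self-adjoint $a,b$ with $ab=0$. So (T2) gives $\alpha_y,\beta_y\in Q^*$ such that
$$\tau\big(y\,\Psi(ux)^*\Psi(ux')\big)=\alpha_y(x^*x')+\beta_y(ux'x^*u^*)\qquad(u\in U(Q),\ x,x'\in Q).$$

Dixmier's averaging theorem applies simultaneously to any finite subset of $Q$. Taking a weak\* limit of the averages gives a mean $m$ on $U(Q)$ with $m_u\,\beta(uzu^*)=\beta(1)\tau(z)$ for all $z\in Q$ and $\beta\in Q^*$. Consequently,
$$m_u\,\tau\big(y\,\Psi(ux)^*\Psi(ux')\big)=\alpha_y(x^*x')+\beta_y(1)\tau(x^*x').\tag{7}$$

Let $\mathcal H$ be the Hilbert space obtained from the algebraic tensor product $Q\odot P$ and the seminorm
$$\Big\|\sum_ix_i\otimes a_i\Big\|^2=m_u\Big\|\sum_i\Psi(ux_i)a_i\Big\|_2^2 .$$
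By (7), left multiplication by each unitary of $Q$ is isometric. This gives a unital \*-representation of $Q$ on $\mathcal H$.

Right multiplication gives a commuting right action of $P$. This action is normal. Indeed, the vectors $w\otimes a$ with $w$ unitary span a dense subspace, and by (6) their vector functionals are $b\mapsto\tau(aba^*|\Psi(1)|^2)$.

Define $\psi(x)=m_u\big(v(u)^*E_P\Psi(ux)\big)\in L_2(P)$, where the mean is taken weakly. By the Cauchy–Schwarz inequality, $V(x\otimes a)=\psi(x)a$ defines a right $P$-modular contraction $V:\mathcal H\to L_2(P)$.

For unitaries $u,w$, (4) and (5) give $\|v(u)^*E_P\Psi(uw)-v(w)\|_1\le6\varepsilon$. So $\operatorname{Re}\tau(v(w)^*\psi(w))\ge1-6\varepsilon$. With $\eta=1\otimes1$, we obtain
$$\|V(w\eta)\|_2\ge\tfrac12\qquad(w\in U(Q)).\tag{8}$$

**Step 3: a finitely generated sub-bimodule.** This is the standard argument of [Po]; see also [BO, Appendix F]. The commutant of the right $P$-action on $\mathcal H$ has a canonical faithful normal semifinite trace $\operatorname{Tr}$. It satisfies $\operatorname{Tr}(V^*V)=\tau(VV^*)\le1$.

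The ultraweakly closed convex hull of $\{w^*V^*Vw:w\in U(Q)\}$ has a unique element $A$ of least $L_2(\operatorname{Tr})$-norm. By uniqueness, $A$ commutes with $Q$. By (8), $\langle A\eta,\eta\rangle\ge1/4$, so $A\ne0$.

A spectral projection of $A$ therefore gives a nonzero $Q$-$P$ sub-bimodule of finite $\operatorname{Tr}$-dimension. Cutting by a suitable central projection of $P$ leaves it nonzero and makes it finitely generated over $P$. It is then isomorphic to $r(\mathbb C^n\otimes L_2(P))$ for a projection $r\in M_n(P)$. The left action is a unital \*-homomorphism $Q\to rM_n(P)r$. ∎

## 5. Semifinite targets and ultrapowers

**Lemma 5.1.** *Let $(N,\tau)$ be semifinite, let $h\in L_1(N)_+$ have norm one, and let $K\ge1$ be an integer. There are a tracial algebra $P$, which is a direct sum of finite-trace corners of $N$, and a contraction $V:L_1(N)\to L_1(P)$, such that whenever $-h\le y\le h$,*
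$$\|Vy\|\le2^{K+1},\qquad\|Vy\|_1\ge\|y\|_1-40/K .$$

*Proof.* For $i,j\in\mathbb Z$, put $p_i=1_{[2^i,2^{i+1})}(h)$ and $q_j=p_j+\dots+p_{j+K-1}$. Then $\sum_i2^i\tau(p_i)\le1$, so $Z=\sum_j2^j\tau(q_j)\le2$.

Let $P=\bigoplus_jq_jNq_j$, with trace $(x_j)\mapsto Z^{-1}\sum_j2^j\tau(x_j)$. Put
$$Vy=\big(Z2^{-j}K^{-1}q_jyq_j\big)_j .$$
The $q_j$ with $j$ in one residue class modulo $K$ are orthogonal. Hence $\|Vy\|_1=K^{-1}\sum_j\|q_jyq_j\|_1\le\|y\|_1$.

Now let $-h\le y\le h$, so that $y=h^{1/2}xh^{1/2}$ with $\|x\|\le1$. Then $\|q_jyq_j\|\le2^{j+K}$, which gives the first bound.

For $l\ge0$ we have $\|p_{i+l}\,y\,p_i\|_1\le2^{1-l/2}\,2^{i+l}\tau(p_{i+l})$. So $y_l=\sum_ip_{i+l}\,y\,p_i$ satisfies $\|y_l\|_1\le2^{1-|l|/2}$ for all $l\in\mathbb Z$. Moreover,
$$y=\sum_ly_l,\qquad K^{-1}\sum_jq_jyq_j=\sum_l(1-|l|/K)_+\,y_l .$$
These two elements differ in $L_1$ by at most $K^{-1}\sum_l|l|\,2^{1-|l|/2}\le40/K$. This gives the second bound. ∎

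**Proposition 5.2.** *Let $M$ be a II₁ factor and $N$ a semifinite algebra.*

1. *If $L_1(M)$ embeds isomorphically into a Banach space ultrapower $L_1(N)_{\mathcal U}$, then $M\prec\prod_{\mathcal U}P_i$, where each $P_i$ is a direct sum of finite-trace corners of $N$.*
2. *If $L_1(M)$ embeds isomorphically into $L_1(N)$, then $M\prec qNq$ for some projection $q$ of finite trace.*

*Proof.* (1) Write $X=L_1(N)_{\mathcal U}$, and suppose $c\|x\|_1\le\|Tx\|_X\le\|x\|_1$. Fix a small $\varepsilon>0$.

Choose a partition for which $\sum\|Te_k\|_X$ is within $\varepsilon c$ of its supremum. This sum is at least $c$. So some nonzero $e=e_k$ satisfies
$$\|Tf\|_X+\|T(e-f)\|_X\le(1+\varepsilon)\|Te\|_X$$
for all projections $f\le e$. Rescale $T$ so that $\|Te\|_X=1$. Then $\|Ts\|_X\ge c$ for every symmetry $s$ of $eMe$, because $\|s\|_1=\|e\|_1$.

Represent $Te$ by a family of polar decompositions $(w_ih_i)$ with $\|h_i\|_1=1$. Let $P_i$ and $V_i$ be given by Lemma 5.1 for $h_i$, and put $\mathcal P=\prod_{\mathcal U}P_i$. If $Tx$ is represented by $(y_i)$, define $T'x=[V_i(w_i^*y_i)]$. By formula (1), this is a well-defined bounded map $L_1(eMe)\to L_1(\mathcal P)$.

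Let $s=2f-e$ be a symmetry of $eMe$, with $Ts$ represented by $(y_i)$. Apply Lemma 2.1 to a representative of $Tf$, for $\mathcal U$-almost all $i$. This gives $z_i$ with $-h_i\le z_i\le h_i$ and
$$\lim_{\mathcal U}\|y_i-w_iz_i\|_1\le\eta:=14(2\varepsilon)^{1/4}.$$
The family $(V_iz_i)$ is bounded in operator norm, so $\|[V_iz_i]\|_1=\lim_{\mathcal U}\|V_iz_i\|_1$. Hence
$$\|T's\|_1\ge c-2\eta-40/K .$$
For small $\varepsilon$ and large $K$ the right side is positive. Theorem D gives $eMe\prec\mathcal P$, and so $M\prec\mathcal P$.

(2) Apply part (1) with a one-point index set. Then compose the resulting map with the projection onto a suitable summand. ∎

## 6. The range $0\le p<1$

We first extend the Nikishin–Maurey factorization theorem (see [Ma]) to noncommutative $L_0$. For related results with values in $L_p$, $0<p<1$, see [PR].

**Theorem 6.1.** *Let $H$ be a Hilbert space, $N$ a tracial algebra, and $T:H\to L_0(N)$ a continuous linear map. For every $\varepsilon>0$ there is a projection $q_0\in N$ with $\tau(1-q_0)<\varepsilon$ such that $x\mapsto q_0T(x)q_0$ is bounded from $H$ to $L_2(N)$.*

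*Proof.* Fix $0<\delta<\min(1,\varepsilon)/200$. Put $\omega(y)=\tau(y^*y(1+y^*y)^{-1})$, and let $g_i$ be independent standard complex Gaussian variables. By continuity and Chebyshev's inequality, we may rescale $T$ so that
$$\mathbb E\,\omega\Big(\sum_ig_iTx_i\Big)\le\delta$$
for every finite family with $\sum\|x_i\|^2\le1$.

Let $I$ be the set of pairs $(q,q')$ of projections of $N$ with $\tau(1-q)\le5\delta$ and $\tau(1-q')\le5\delta$.

**Step 1: finite families.** We show that for each such family, some $(q,q')\in I$ satisfies $\sum_i\|qT(x_i)q'\|_2^2\le1$.

Choose a projection $r_0$ with $\tau(1-r_0)\le\delta$ such that all $A_i=T(x_i)r_0$ are bounded. Put
$$X=\sum_ig_iA_i,\qquad l=(1+XX^*)^{-1},\qquad r=(1+X^*X)^{-1}.$$
Then $\omega(X)=\sum_ig_i\,\tau(rX^*A_i)$, and
$$\frac{\partial}{\partial\bar g_i}(rX^*)=rA_i^*(1-XrX^*)=rA_i^*l .$$
Gaussian integration by parts gives
$$\mathbb E\sum_i\tau(rA_i^*lA_i)=\mathbb E\,\omega(X)\le\delta .$$

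Fix an outcome for which $\omega(X)+\sum_i\tau(rA_i^*lA_i)\le2\delta$. Put $q=1_{[1/2,1]}(l)$ and $q'=1_{[1/2,1]}(r)\wedge r_0$. Since $\tau(1-l)=\tau(1-r)=\omega(X)$, the pair $(q,q')$ lies in $I$. Since $q\le2l$ and $q'\le2r$, we get $\sum_i\|qT(x_i)q'\|_2^2\le8\delta\le1$.

**Step 2: one pair in a larger algebra.** For $x\in H$ and $K>0$, consider the bounded function
$$(q,q')\mapsto\min\big(K,\|qT(x)q'\|_2^2\big)-\|x\|^2$$
on $I$. By Step 1 and homogeneity, every nonnegative linear combination of these functions takes a value $\le0$. By the Hahn–Banach theorem, some mean $m$ on $I$ is $\le0$ on all of them.

Let $\mathcal N=\prod_mN\supset N$. The two coordinates of $I$ define projections $q,q'\in\mathcal N$ with $\tau(1-q),\tau(1-q')\le5\delta$. By (1),
$$\|qT(x)q'\|_2\le\|x\|\qquad(x\in H).\tag{9}$$

**Step 3: a lower bound inside $N$.** Form the free product of 36 copies of $\mathcal N$, amalgamated over $N$. Write $a_j$ for the $j$-th copy of $a\in\mathcal N$, and write $E=E_N$. We find $s\in N$ with
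$$0\le s\le\sum_{j=1}^{36}q_j,\qquad\tau(\ker s)\le12\delta.\tag{10}$$

For positive invertible $a,b$, put $a:b=(a^{-1}+b^{-1})^{-1}$. This is increasing in both variables. Fix $0<\eta\le\delta$ and put $b=q+\eta$. On positive invertible elements of $N$, define the increasing map
$$\Gamma(s)=\delta:\big(2E(s:b)\big).$$
We always have $\Gamma(s)\le\delta$. If $s\ge\eta/3$, then $s:b\ge\eta/4$, and so $\Gamma(s)\ge\eta/3$. Hence the iterates $\Gamma^n(\delta)$ decrease strongly to a fixed point $s_\eta\ge\eta/3$. These fixed points decrease as $\eta$ decreases.

Put
$$k=s_\eta^{-1/2}(s_\eta:b)s_\eta^{-1/2}=1-s_\eta^{1/2}(s_\eta+b)^{-1}s_\eta^{1/2}.$$
Then $0\le k\le1$ and $s_\eta^{1/2}ks_\eta^{1/2}\le b$. The fixed point equation reads
$$1=s_\eta/\delta+\tfrac12E(k)^{-1}.$$
It follows that $E(k)\ge1/2$ and
$$0\le1-2s_\eta/\delta=E(k)^{-1}-1\le2(1-E(k)).$$
Since $s_\eta\le\delta$,
$$\tau(1-k)=1-\tau\big(b(s_\eta+b)^{-1}\big)\le\tau\big(\delta(\delta+b)^{-1}\big)\le6\delta .$$
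Hence $\tau(1-2s_\eta/\delta)\le12\delta$.

Apply (T4) to the elements $k_j-E(k)$. It gives $\sum_jk_j\ge18-13\ge1$, and therefore $s_\eta\le\sum_j(q_j+\eta)$. The limit $s=\lim_{\eta\downarrow0}s_\eta$ satisfies (10).

**Step 4: conclusion.** Put $f=\bigwedge_jq_j'$ and $t=E(f)$. Then $\tau(\ker t)\le\tau(1-f)\le180\delta$. By (9) and (10),
$$\|s^{1/2}T(x)t^{1/2}\|_2^2=\|s^{1/2}T(x)f\|_2^2\le\sum_j\|q_jT(x)q_j'\|_2^2\le36\|x\|^2 .$$
Take $q_0=1_{[\lambda,\infty)}(s)\wedge1_{[\lambda,\infty)}(t)$ with $\lambda>0$ small. ∎

**Lemma 6.2.** *Let $M,N$ be tracial algebras, $0\le p<1$, and $T:L_p(M)\to L_p(N)$ a continuous linear map. There are projections $q\in N$, with $\tau(q)$ arbitrarily close to $1$, such that $S=qT(\cdot)q$ is bounded from $L_1(M)$ to $L_1(N)$.*

*Proof.* Write $|y|_p=\|y\|_p^p$ for $p>0$, and $|y|_0=\operatorname{rk}y$. We first arrange that
$$|Sx|_p\le C|x|_p.\tag{11}$$
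For $p>0$ this is automatic.

Let $p=0$ and $\varepsilon>0$. Choose $\delta>0$ such that $\rho(x)\le\delta$ implies $\rho(Tx)\le\varepsilon$. Applying this to large multiples of $x$ shows that $\operatorname{rk}x\le\delta$ implies $\operatorname{rk}Tx\le\varepsilon$. So $x\mapsto\operatorname{rk}Tx$ is a continuous $[0,1]$-valued function for the complete rank metric.

Ekeland's variational principle gives $x_0$ with $\operatorname{rk}x_0\le\delta$ and
$$\operatorname{rk}T(x_0+x)\le\operatorname{rk}Tx_0+\delta^{-1}\operatorname{rk}x\qquad(x\in L_0(M)).$$
Let $l$ and $r$ be the left and right supports of $X=Tx_0$. They have trace at most $\varepsilon$. For $A=Tx$ and $\lambda\to0$,
$$(l+\lambda^{-1}l^\perp)(X+\lambda A)\to X+l^\perp A\quad\text{in measure}.$$
The limit has rank $\operatorname{rk}X+\operatorname{rk}(l^\perp Ar^\perp)$. By lower semicontinuity, $\operatorname{rk}(l^\perp T(x)r^\perp)\le\delta^{-1}\operatorname{rk}x$. So (11) holds for every $q\le l^\perp\wedge r^\perp$.

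In both cases, apply Theorem 6.1 to $T|_{L_2(M)}$. After shrinking $q$ slightly and enlarging $C$, we also have $\|Sx\|_2^2\le C\|x\|_2^2$. Since $\lambda\le\lambda^p+\lambda^2$ for $\lambda>0$, every partial isometry $v$ satisfies
$$\|Sv\|_1\le|Sv|_p+\|Sv\|_2^2\le2C\|v\|_1 .$$
Every $x\in M$ is a norm limit of finite sums $\sum c_jv_j$, with partial isometries $v_j$, scalars $c_j\ge0$, and $\sum c_j\|v_j\|_1\le\|x\|_1$. So $\|Sx\|_1\le2C\|x\|_1$ on $M$, and hence on $L_1(M)$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Assume (a), and let $\pi:M\to M_n(N)$ be the given map. It scales the trace, so it extends to an isomorphic embedding of $L_p(M)$ for every $p\ge0$. For $p>0$ this is a multiple of an isometry.

In $L_1$, the range is 1-complemented by compression to $\pi(1)$ followed by a conditional expectation. This gives (c). Some matrix entry of $\pi$ is nonzero, which gives (d) for every $p$.

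Clearly (c) implies (b). Proposition 5.2(2) shows that (b) implies (a), since finite-trace corners of $N\bar\otimes B(\ell_2)$ are amplifications of $N$.

It remains to show that (d) implies (a). We use the splitting argument known for narrow operators [PP]. Suppose $M\not\prec N$. Let $T:L_p(M)\to L_p(N)$ be continuous, and let $S=qT(\cdot)q$ be as in Lemma 6.2.

Let $e\in M$ be a nonzero projection. Then $eMe\not\prec N\oplus\mathbb C$. Apply Theorem D to the map $x\mapsto(Sx,\tau(x))$ on $L_1(eMe)$. It gives projections $f\le e$ for which $\|2Sf-Se\|_1$ and $|2\tau(f)-\tau(e)|$ are both arbitrarily small.

Fix $0<\eta<\tau(e)$. Iterating, we obtain projections $e\ge f_1\ge f_2\ge\cdots$ such that, for all $n$,
$$\|S(2^nf_n)-Se\|_1<\eta,\qquad|2^n\tau(f_n)-\tau(e)|<\eta .$$
Since $p<1$, we have $2^nf_n\to0$ in $L_p(M)$. So $S(2^nf_n)\to0$ in measure, and lower semicontinuity gives $\|Se\|_1\le\eta$.

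Thus $S$ vanishes on all projections, and so $S=0$. Letting $\tau(q)\to1$ gives $T=0$. ∎

**Proof of the Corollary.** By Theorem A, an isomorphic embedding $L_p(M)\to L_p(N)$ with $0\le p\le1$ implies $M\prec N$. Recall also that group factors are isomorphic to their opposites.

1. Every II₁ subfactor of $R^t\cong R$ is isomorphic to $R$ [Co]. The second assertion is Theorem A(d) with $p=0$.
2. The last three factors are not hyperfinite, so none of them is $\prec R$. By solidity [Oz], $L\mathbb F_2\bar\otimes R\not\prec L\mathbb F_2$. By [CJ], $L(SL_3(\mathbb Z))$ does not embed into an amplification of the factor of a group with the Haagerup property. The other three factors are of this kind.
3. Popa and Vaes [PV1] assign to each countably infinite group $\Gamma$ a countable icc group $H_\Gamma$. The factor $L(H_\Gamma)$ embeds into an amplification of $L(H_\Lambda)$ if and only if $\Gamma$ embeds into $\Lambda$. Take $\Gamma=\bigoplus_{\ell\in A}\mathbb Z/\ell\mathbb Z$, where $A$ ranges over continuum many almost disjoint infinite sets of primes. ∎

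**Proof of Theorem B.** Necessity follows from Theorem A.

For sufficiency, let $\mathcal M,\mathcal N$ denote $M\bar\otimes B(\ell_2)$ and $N\bar\otimes B(\ell_2)$ in the first case, and $M$ and $N$ in the second. If $M\prec N$, there is a trace-scaling embedding of $\mathcal M$ or $\mathcal M^{\rm op}$ into a corner of $\mathcal N$. In the first case, tensor the given map with $B(\ell_2)$. In the second, $M_n(N)$ is a corner of $N^t\cong N$ for a large $t$ in the fundamental group.

So each of $X=\mathcal M_*$ and $Y=\mathcal N_*$ is isomorphic to a complemented subspace of the other.

In both cases $\mathcal M$ contains infinitely many orthogonal projections whose corners are isomorphic to $\mathcal M$. So $X\cong\ell_1(X)\oplus Z$ for some $Z$, and
$$X\cong\ell_1(X)\oplus\ell_1(X)\oplus Z\cong\ell_1(X)\oplus X\cong\ell_1(X).$$
Pełczyński's decomposition method, used as in [HRS], now gives $X\cong Y$. ∎

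**Proof of Theorem C.** The hypothesis implies that $L_1(M)$ embeds isomorphically into an ultrapower of $S_1$. By Proposition 5.2(1), $M\prec\prod_{\mathcal U}P_i$, where each $P_i$ is a direct sum of matrix algebras.

A corner of $M_n(\prod_{\mathcal U}P_i)$ is again a tracial ultraproduct of hyperfinite algebras. Thus $M$ or $M^{\rm op}$ has a trace-preserving embedding into such an ultraproduct. Since it has separable predual, it embeds into $R^\omega$. As $R\cong R^{\rm op}$, the factor $M$ embeds into $R^\omega$.

Now suppose that $M$ is isomorphic as a Banach space to a quotient of $B(H)$. Then $M_*\subset M^*$ embeds into $B(H)^*=S_1(H)^{**}$. By local reflexivity the hypothesis of the theorem holds, so $M$ embeds into $R^\omega$. By [JNVWY], some II₁ factor with separable predual does not embed into $R^\omega$. ∎
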